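\documentclass[a4paper]{amsproc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\fX}{{\mathfrak X}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}

\title[Almost good reduction]{Almost good reduction for smooth proper varieties over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
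\subjclass[2020]{14G22 (primary), 14E15, 14G20, 14F30 (secondary)}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety over a $p$-adic field and let $\varepsilon>0$ be rational. We prove that over a finite extension of the ground field $X$ has a projective model with reduced special fiber whose Jacobian ideal contains $p^{\varepsilon}$. This approximate form of the semistable reduction conjecture holds in every dimension and for every $p$, and involves no alteration. More generally, such models are cofinal among the formal models of any smooth proper rigid space over an algebraically closed field of residue characteristic $p$. The proof is a descending induction on the volume defined by the K\"ahler seminorm.
\end{abstract}

\maketitle

\section*{Introduction}
Let $K$ be a complete discretely valued field of residue characteristic $p>0$ and let $X$ be a smooth proper variety over $K$. The semistable reduction conjecture predicts that $X$ acquires a semistable model over a finite extension of $K$. This is known for curves \cite{DM} and for abelian varieties \cite{Kun}. In residue characteristic zero a polystable version is known over arbitrary valuation rings \cite{ALPT}. In residue characteristic $p$, the general theorems replace $X$ by an alteration \cite{dJ} or by an \'etale covering \cite{T3,Zav}. The degrees of these maps may be divisible by $p$, so they lose integral information. The existence of a semistable model is therefore a hypothesis in much of integral $p$-adic Hodge theory (see for instance \cite{CK}).

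Our starting point is the log prismatic Dieudonn\'e theory of W\"urthen--Zhao \cite{WZ}. It rests on the observation that degeneration becomes invisible over the ring of integers $\cO_C$ of a completed algebraic closure $C$ of $K$: the log $p$-divisible group of a semistable abelian variety becomes a classical $p$-divisible group there. For the variety itself this is false, since a Tate curve has bad reduction over every extension. It is however almost true. Over $K(\pi^{1/n})$ the singularities of a Tate curve can be taken to be $xy=\pi^{1/n}$, so the failure of smoothness is killed by an element of arbitrarily small valuation. We show that the same holds for every smooth proper variety.

To state this, let $C$ be any complete algebraically closed non-archimedean field of residue characteristic $p$ and let $\varpi\in\cO_C$. We call an admissible formal $\cO_C$-scheme \emph{$\varpi$-smooth} if it is covered by open subschemes $\Spf A$, with $A=\cO_C\langle x_1,\dots,x_n\rangle/I$, for which there is an $A$-linear map
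\[
\psi:\bigoplus_{i=1}^n A\,dx_i\longrightarrow I/I^2\qquad\text{with}\qquad \psi\circ d=\varpi\ \text{ on } I/I^2 .
\]
Equivalently, $\varpi$ kills $\Ext^1$ from the naive cotangent complex to every $A$-module. The condition therefore depends neither on the presentation nor on the affine covering. It says that $\varpi$ lies in the Jacobian ideal in the sense of \cite[\S 5.4]{GR}, the ideal which governs the lifting theorems of Elkik \cite{Elk}. For a unit $\varpi$ it is smoothness. We make the same definition for schemes, using polynomial presentations.

\begin{thm}\label{main}
Let $X$ be a smooth proper rigid space over $C$, let $\fX_0$ be an admissible formal model of $X$ and let $\varpi\in\cO_C$ with $0<|\varpi|<1$. Then there is an admissible blow-up $\fX\to\fX_0$ such that $\fX$ is $\varpi$-smooth and has reduced special fiber.
\end{thm}

The content of the theorem is that $|\varpi|$ may be arbitrarily close to $1$.

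\begin{cor}\label{arith}
\begin{enumerate}
\item Let $\mathcal X_0$ be a flat proper $\cO_K$-scheme with smooth generic fiber and let $\varpi\in\bar K$ with $0<|\varpi|<1$. There are a finite extension $L/K(\varpi)$ and a blow-up $\mathcal X$ of $\mathcal X_0\otimes\cO_L$, centered in the special fiber, which is $\varpi$-smooth and has geometrically reduced special fiber. If $\mathcal X_0$ is projective, so is $\mathcal X$.
\item Let $X$ be a smooth projective variety over a number field $F$. There is an integer $N\geq1$ such that, for every $n\geq 1$, the variety $X$ has an $N^{1/n}$-smooth flat projective model over the ring of integers of a finite extension of $F$.
\end{enumerate}
\end{cor}

We also deduce that on such a model the Hodge--Tate comparison of Bhatt--Morrow--Scholze holds up to $\varpi$ (Corollary \ref{HT}).

The proof uses no invariant of singularities. To each Berkovich point $z$ we attach a number $\kappa(z)$, which measures the largest polydisc lying over $z$ after extension of scalars. Near $z$ these polydiscs spread out to a family. A model is almost smooth where its residue classes are almost filled by the polydiscs of such a family. The main difficulty is global: a blow-up made for the sake of one point extends far from that point, and may cut the polydiscs chosen elsewhere. We treat the points in order of decreasing $\kappa$. Two families which meet then have almost the same volume, and hence almost agree. This allows us to choose all centers of blow-ups invariant under all families constructed so far. The errors do not accumulate, because each new family is compared directly with $\kappa$. A family of very small polydiscs, fixed at the start, bounds the number of steps.

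The function $\kappa$ is the reciprocal of Temkin's K\"ahler seminorm on top forms \cite{T2}, and the polydiscs are in the spirit of Dwork's generic discs. The two deep inputs are the flatness of the cotangent complex of a valuation ring, due to Gabber--Ramero \cite{GR}, and the toric perfectoid covers of Faltings and Scholze \cite{Sch}. The strategy of working along valuations and then patching goes back to Zariski. For resolution of singularities it has been carried out up to dimension three \cite{CP}; see \cite{T4} for the corresponding non-archimedean conjectures. Proofs of resolution over perfect fields of positive characteristic have recently been announced (see \cite{Tian} and the account in \cite{JS}). We use no resolution, local uniformization or alteration theorem. We do not prove the semistable reduction conjecture itself.

\section{Frames}
In this section we introduce the families of polydiscs with which we work. We use Berkovich spaces \cite{Ber}. All affinoids are strictly affinoid, and a \emph{domain} is a finite union of affinoid domains. We write $\cO^+(V)$ for the ring of functions bounded by $1$ on $V$. A \emph{geometric point} is a point with values in a complete algebraically closed extension $C'$ of $C$.

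For Theorem \ref{main} we may assume that $X$ is connected of dimension $d\geq1$. It is a compact Hausdorff space without boundary. The letters $\theta,\sigma,\rho,r,s$ denote elements of $|C^\times|$ which are less than $1$. If $u$ is a tuple of functions, then $|u|$ is the maximum of the $|u_i|$, and $u/\sigma$ is $u$ divided by a constant of absolute value $\sigma$. We denote the open and closed unit polydiscs of dimension $d$ by $D$ and $\bar D$.

Let $V\subset X$ be affinoid and let $u\in\cO(V)^d$ be \'etale coordinates, so that $du=du_1\wedge\dots\wedge du_d$ vanishes nowhere. We have the divided power derivatives $\partial_u^{[\alpha]}$ on $\cO(V)$. By the inverse function theorem their operator norms, for the supremum norm, grow at most exponentially in $|\alpha|$.

\begin{defn}
The pair $(V,u)$ is a \emph{frame} if all $\partial_u^{[\alpha]}$ have norm at most $1$. In this case $f\mapsto\sum_\alpha\partial_u^{[\alpha]}(f)T^\alpha$ defines an action $(T,x)\mapsto\tau_T(x)$ of the additive group $D$ on $V$, with $u(\tau_Tx)=u(x)+T$. The orbit $Q_u(x)\cong D_{C'}$ of a geometric point $x$ is its \emph{cell}. We write $\sigma Q_u(x)$ for the smaller cell $Q_{u/\sigma}(x)$.
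\end{defn}

Conversely, $(V,u)$ is a frame if through every geometric point $x$ of $V$ there is a section of $u$ over $u(x)+D$ with values in $V$. In particular, an affinoid domain in a frame which is a union of cells is again a frame. When we compare a cell with a subset of $X$, we mean its image in $X$.

We will often use two facts about a function $f$ on $D$. If $f$ is invertible, or if $|f|\leq|f(0)|$, then $|f|$ is constant. If $|f|\leq 1$, then $|f(T)-f(0)|\leq|T|$ (the Schwarz lemma).

\begin{lem}\label{compare}
Let $(V,u)$ and $(V',u')$ be frames and let $x$ be a geometric point of $V\cap V'$.
\begin{enumerate}
\item Assume that $u$ extends to an affinoid containing $V$ and $Q_{u'}(x)$, and that $|u|\leq\theta^{-1}$ on $Q_{u'}(x)$. Then $\theta Q_{u'}(x)\subset Q_u(x)$.
\item Assume that $Q_{u'}(x)\subset Q_u(x)$. Then $\sigma Q_{u'}(x)\subset\sigma Q_u(x)$ for all $\sigma$. If moreover $|du/du'|(x)\geq\rho$, then $\rho^2Q_u(x)\subset Q_{u'}(x)$.
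\end{enumerate}
\end{lem}
\begin{proof}
Put $F(T)=u(\tau'_Tx)-u(x)$. In (1) we have $|F|<1$ on $\theta D$ by the Schwarz lemma. The maps $T\mapsto\tau'_Tx$ and $T\mapsto\tau_{F(T)}x$ agree to infinite order at $0$, since $u$ is \'etale at $x$. Hence they agree on $\theta D$.

In (2) the series $F$ has integral coefficients and no constant term, which gives the first claim. If $|\det F'(0)|\geq\rho$, then by Hensel's lemma $F(T)=S$ is solvable whenever $|S|<\rho^2$.
\end{proof}

Several frames on one affinoid need not commute. The next lemma shows that, after an arbitrarily small shrinking, they still generate a manageable group. For a finitely generated open ideal $I$ we denote by $|I|$ the maximum of the absolute values of a set of generators.

\begin{lem}\label{hull}
Let $(V,u_j)_{j\in J}$ be finitely many frames on the same affinoid and fix $s$. Let $\Gamma$ be the group of automorphisms of $V$ generated by their translations $\tau^j_a$, with $a\in C^d$ and $|a|\leq s$.
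\begin{enumerate}
\item There is a continuous $\Gamma$-invariant map $\xi:V\to V$ with
\[
|f(\xi(y))|=\max_{\gamma\in\Gamma}|f(\gamma y)|\qquad(f\in\cO(V)).
\]
The point $\xi(y)$ lies in the closure of $\Gamma y$, and $\xi(\xi(y))=\xi(y)$. We have $s^{|\alpha|}|\partial_{u_j}^{[\alpha]}f(\xi(y))|\leq|f(\xi(y))|$.
\item Let $Z\subset V$ be a $\Gamma$-stable domain. Then $y\in Z$ if and only if $\xi(y)\in Z$. There are finitely generated open ideals $I'\subset I$ of $\cO^+(V)$ such that $Z=\{|I'|=|I|\}$ and $|I|$ is constant on every cell $sQ_{u_j}(x)$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $|c|=s$, and let $\mathcal D$ be the set of words in the operators $c^{|\alpha|}\partial_{u_j}^{[\alpha]}$ with $\alpha\neq0$, including the empty word. There are finitely many words of each total order $n$, and they have norm at most $s^n$. So
\[
\|f\|_y=\max_{\Delta\in\mathcal D}|\Delta f(y)|
\]
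exists and is continuous in $y$.

For $\gamma=\tau^{j_1}_{a_1}\cdots\tau^{j_n}_{a_n}$, the value of $\gamma^*f$ at $y$ is a restricted power series over $\cH(y)$ in the $a_i/c$. Its coefficients are of the form $\Delta f(y)$, and any finite set of words occurs for a suitable sequence $j_1,\dots,j_n$. The residue field of $C$ is infinite, so finitely many such series attain their Gauss norms at a common $C$-point. Hence $\|f\|_y=\max_\gamma|f(\gamma y)|$, and for finitely many $f$ the maximum is attained at a common $\gamma$. It follows that $\|\cdot\|_y$ is multiplicative, and that the point $\xi(y)$ which it defines lies in the closure of $\Gamma y$. The remaining claims of (1) are now clear.

Membership in $Z$ is decided by the absolute values of finitely many functions, because $Z$ is a finite union of rational domains. This gives the first claim of (2).

Next, $Z$ comes from an open subset of the blow-up of some open ideal $H\subset\cO^+(V)$. This subset is a finite union of sets $D_+(g_b)$ with $g_b\in H^n$. Put $I_1=H^n$ and $I_1'=(g_b)_b+cI_1$, so that $Z=\{|I_1'|=|I_1|\}$. Choose generators of $I_1'$ and extend them to generators of $I_1$. Let $I'$ and $I$ be generated by their images under $\mathcal D$. These ideals are finitely generated, since they are open and the norms of the words tend to zero. We have $|I|=|I_1|\circ\xi$ and $|I'|=|I_1'|\circ\xi$, so $Z=\{|I'|=|I|\}$. Finally, the Taylor formula gives $|I|(\tau^j_Tx)\leq|I|(x)$ for $|T|\leq s$, and equality follows by symmetry.
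\end{proof}

\section{The K\"ahler volume}
We refer to \cite{BL} for formal models. After a blow-up we may assume that $\omega_X$ extends to a line bundle on $\fX_0$. This gives a continuous metric $\|\cdot\|$ on $\omega_X$, which we fix. For \'etale coordinates $u$ we put $\vol_u=\|du\|^{-1}$. This is to be thought of as the volume of the cells of $u$; note that $\vol_{u/\sigma}=\sigma^d\vol_u$.

\begin{defn}
The \emph{K\"ahler volume} of $z\in X$ is
\[
\kappa(z)=\inf\bigl\{\|\dlog f_1\wedge\dots\wedge\dlog f_d\|_z^{-1}\ :\ f_1,\dots,f_d\in\cO_{X,z}^\times\bigr\}\in[0,\infty).
\]
\end{defn}

The function $\kappa$ is upper semicontinuous, and hence bounded. If $V_0$ is an affinoid neighborhood of $z$, it suffices to take the infimum over $f_i\in\cO(V_0)$ with $f_i(z)\neq0$. Indeed, on a small rational neighborhood every germ is a limit of quotients of such functions, and the wedge product is multilinear.

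We will use the following two results.
\begin{itemize}
\item If $E/C$ is an extension of valued fields, then the cotangent complex $L_{\cO_E/\cO_C}$ is a torsion-free, hence flat, $\cO_E$-module in degree zero \cite[Thm.~6.5.8(ii) and Thm.~6.5.20]{GR}. Here it is used that $C$ is algebraically closed.
\item If $C'$ is spherically complete, then $\cO_{C'}$ is pure-injective. So $\Ext^1_{\cO_{C'}}(M,\cO_{C'})=0$ for every flat module $M$ \cite[Ch.~XIII]{FS}.
\end{itemize}

\begin{prop}\label{local}
Let $z\in X$ with $\kappa(z)>0$, let $V_0$ be an affinoid neighborhood of $z$ and fix $\theta$. Then there is $v\in\cO(V_0)^d$, \'etale at $z$, with
\[
|v(z)|<\theta^{-1}\qquad\text{and}\qquad\theta\kappa(z)<\vol_v(z)<\kappa(z),
\]
and with the following property. The point $z$ has a basis of affinoid neighborhoods $V$ such that $(V,v)$ is a frame and $v$ makes $V$ finite \'etale over a rational domain of a polydisc.
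\end{prop}
\begin{proof}
Let $\rho$ be close to $1$. Choose $f_1,\dots,f_d\in\cO(V_0)$ with $\rho\leq|f_i(z)|\leq1$ and
\[
\|\dlog f_1\wedge\dots\wedge\dlog f_d\|_z\geq\rho/\kappa(z).
\]
Put $v=f/\rho^5$. Then $\rho^{5d}\kappa(z)\leq\vol_v(z)\leq\rho^{4d-1}\kappa(z)$, so the required inequalities hold if $\rho^{5d}>\theta$. We first show that
\begin{equation}\label{taylor}
|\partial_v^{[\alpha]}g(z)|\leq\rho^{|\alpha|}|g(z)|\qquad\text{for all }g\in\cO_{X,z}.
\end{equation}

Replacing $f_i$ by a unit $g$ in the definition of $\kappa$, we find
\[
|(\partial g/\partial f_i)(z)|\leq\rho^{-2}|g(z)|.
\]
Adding small constants shows that this also holds when $g(z)=0$. So for $|c|=\rho^2$ the operators $c\,\partial/\partial f_i$ induce derivations $\delta_i$ of $E=\cH(z)$ which preserve $\cO_E$.

Let $C'\supset E$ be algebraically closed and spherically complete. The obstructions to lifting
\[
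\cO_E\to\cO_{C'}[T]/(T)^2,\qquad g\mapsto g+\textstyle\sum_i\delta_i(g)T_i,
\]
to higher order lie in sums of copies of $\Ext^1(L_{\cO_E/\cO_C},\cO_{C'})$. This group vanishes by the two results above. We obtain a homomorphism of $\cO_C$-algebras $\cO_E\to\cO_{C'}[[T]]$. Its extension to $E$ does not increase norms, as $|C^\times|$ is dense. It thus defines a morphism $h:D_{C'}\to X_{C'}$ all of whose points lie over $z$.

The series $f\circ h-f(z)$ has integral coefficients and linear part $cT$. By Hensel's lemma it has a right inverse on $\rho^4D$. So $v$ has a section over $v(z)+\rho^{-1}D$ which lies over $z$. The restriction of $g$ to this section is its Taylor series, and it is bounded by $|g(z)|$. This proves \eqref{taylor}.

Let $g$ be a non-zero polynomial on $\mathbb A^d$. By \eqref{taylor} it does not vanish at the point $v(z)$, and there $|\partial^{[\alpha]}g|<|g|$ for $\alpha\neq0$. Consider the conditions
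\[
a\leq|g|\leq b,\qquad|\partial^{[\alpha]}g|\leq e\quad(\alpha\neq0),
\]
where $e<a<b$ are chosen such that all inequalities are strict at $v(z)$. They are invariant under translation by $\bar D$. Imposing them for finitely many $g$, including the coordinates, we get a basis of $\bar D$-invariant rational neighborhoods $R$ of $v(z)$.

Since $X$ has no boundary, $v$ is finite \'etale from a neighborhood of $z$ to a neighborhood of $v(z)$, with $z$ as the only point over $v(z)$. The preimages $V$ of the small $R$ form a basis of neighborhoods of $z$. For such a $V$ consider the finite \'etale covering
\[
Y=\{(x,T,x')\in V\times\bar D\times V: v(x')=v(x)+T\}\longrightarrow V\times\bar D .
\]
By \eqref{taylor} it has a section over $\bar D_{\cH(z)}$, the fiber above $z$, which meets the diagonal at $T=0$. The image of this section is open and closed in the fiber of $Y\to V$ over $z$.

As $Y\to V$ is a map of compact Hausdorff spaces, after shrinking $R$ this image extends to an open and closed subset $Y'\subset Y$. After shrinking $R$ again, $Y'$ has degree one over $V\times\bar D$ and contains all points $(x,0,x)$. It then provides the sections which make $(V,v)$ a frame, for this $R$ and all smaller ones.
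\end{proof}

\section{Adapted models}
Call a model \emph{normal} if its affine open subschemes are of the form $\Spf\cO^+(V)$, or equivalently if its special fiber is reduced. Since $C$ is algebraically closed, normalization is finite \cite[\S 6.4]{BGR}. It is an admissible blow-up: if $A^+$ is the normalization of $A$, blow up the ideal $bA^+\subset A$ for a small constant $b\neq0$. A composite of admissible blow-ups is again one \cite{BL}.

We may therefore assume that $\fX_0$ is normal. From now on a \emph{model} is obtained from $\fX_0$ by a finite sequence of normalized admissible blow-ups. We fix a finite affine covering of $\fX_0$, with generic fibers $E_a$. Every model has a basis of affine opens whose generic fibers are rational domains in some $E_a$. A domain is \emph{open in} a model $\fX$ if it is the generic fiber of an open subscheme. It is then open in every blow-up of $\fX$.

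\begin{lem}\label{separate}
Let $P'$ and $P$ be open in $\fX$, with $P'\subset\Int P$. Then there is a domain $Z$, open in $\fX$, with $X\setminus P\subset Z\subset X\setminus P'$.
\end{lem}
\begin{proof}
By compactness some domain satisfies the two inclusions, and it is open in some blow-up of $\fX$. In that blow-up the closure of the special fiber of $P'$ is contained in the special fiber of $P$. By properness the same holds in $\fX$. Take for $Z$ the generic fiber of the complement of this closure.
\end{proof}

\begin{defn}
A model $\fX$ is \emph{adapted} to a family $\cF$ of frames if every cell of $\cF$ lies in the generic fiber of an affine open subscheme of $\fX$. We write $\sigma\cF$ for the family of frames $(V,u/\sigma)$ with $(V,u)\in\cF$.

A frame $(V,u)$ is \emph{standard} if $u$ makes $V$ finite \'etale over a rational domain of a polydisc, and each $V\cap E_a$ is a (possibly empty) rational domain in $V$.
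\end{defn}

Let $\fX$ be adapted to $(V,u)$. By the Schwarz lemma each cell specializes to a single point of $\fX$. Hence a domain which is open in $\fX$ contains every cell which it meets. Moreover $\|\omega\|$ is constant on cells for every nowhere vanishing form $\omega$ on $V$. Since $du$ is invariant, the translations preserve the metric.

\begin{lem}\label{small}
Let $\fX$ be a model. All sufficiently small frames in Proposition \ref{local} are standard, and $\fX$ is adapted to them.
\end{lem}
\begin{proof}
Near $z$, an affinoid domain of $X$ is either empty or of the form $\{|g_1|\leq1,\dots,|g_k|\leq1\}$ with $g_i\in\cO_{X,z}^\times$ \cite[Thm.~2.4 and Thm.~3.1]{T1}. Apply this to the $E_a$ and to a finite affine covering of $\fX$, and note that units have constant absolute value on cells.
\end{proof}

All our blow-ups come from the following proposition. It makes a domain open without cutting cells, including the cells far away from that domain.

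\begin{prop}\label{open}
Let $\fX$ be adapted to a finite family of frames $\cF$. Let $(V,u_j)_{j\in J}$ be finitely many frames on one affinoid, and let $Z\subset W\subset V$ be domains. Assume that
\begin{enumerate}
\item $W$ is open in $\fX$;
\item every cell of $\cF$ which meets $W$ lies in a cell of some $(V,u_j)$;
\item for every $j$, the domain $Z$ is a union of cells of $(V,u_j)$.
\end{enumerate}
Then for every $\sigma$ there is a normalized blow-up of $\fX$ which is adapted to $\sigma\cF$ and in which $Z$ is open.
\end{prop}
\begin{proof}
Put $s=\sigma^{1/2}$, and let $I'\subset I$ be the ideals given by Lemma \ref{hull}(2). Since $\fX$ is normal, they generate ideals on the open subscheme $\mathfrak W$ with generic fiber $W$. By Lemma \ref{compare}(2), the function $|I|$ is constant on the cells of $s\cF$ which lie in $W$. Choose a finitely generated open ideal $I_0$ on $\fX$ which extends $I\cO_{\mathfrak W}$, and a non-zero constant $b\in I_0$.

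Let $(U,u)\in\cF$. Let $U'$ be the generic fiber of a member of a finite affine covering of $\fX$, on which $I_0=(f_1,\dots,f_k)$. Then $(U\cap U',u)$ is a frame, and the set
\[
\Bigl\{x\in U\cap U':\ \max_{i,\ \alpha\neq0}\sigma^{|\alpha|}|\partial_u^{[\alpha]}f_i(x)|\geq|I_0|(x)\Bigr\}
\]
is compact. It does not meet $W$, because on $W$ we have $s^{|\alpha|}|\partial_u^{[\alpha]}f_i|\leq|I_0|$ and $\sigma<s$. Let $B$ be the union of these finitely many compact sets. Then $|I_0|$ is constant on every cell of $\sigma\cF$ which is not contained in $B$.

Let $\mathfrak g$ be a finitely generated ideal on $\fX$ which contains a constant of absolute value $s$ and whose vanishing locus is the complement of $\mathfrak W$. On a cell of $\sigma\cF$, a local section of $\cO_\fX$ varies by less than $\sigma$. So $|\mathfrak g|$ is constant on these cells. Since $|\mathfrak g|<1$ on the compact set $B$, we have $|\mathfrak g|^n<|b|$ on $B$ for large $n$. Put
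\[
H=\mathfrak g^nI_0+(b).
\]
Then $|H|=|b|$ on $B$, and so $|H|$ is constant on all cells of $\sigma\cF$.

Let $Q$ be such a cell, and let $g$ be a local generator of $H$ with $|g|=|H|$ at one geometric point of $Q$. Then $|g|=|H|$ on all of $Q$, so $Q$ lies in the $g$-chart of the blow-up of $H$. Hence the normalized blow-up is adapted to $\sigma\cF$. Over $\mathfrak W$ we have $H=I$. So $I$ becomes invertible there, and $Z$ comes from the open locus where $I'=I$.
\end{proof}

\section{The induction on the volume}
We now construct the model. The result of this section is the following geometric form of Theorem \ref{main}.

\begin{thm}\label{geometric}
For every $r$ there is a model $\fX$ covered by affine opens whose generic fibers $U$ have the following property. There is a frame $(U,u)$ with $|u|\leq r^{-1}$, and the map $u$ from $U$ to the closed polydisc of radius $r^{-1}$ is a composite of rational embeddings and a finite \'etale map.
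\end{thm}

\subsection{Systems of charts}
We will have to shrink the domains of our frames a bounded number of times, so we provide for this in advance.

\begin{defn}
A \emph{chart} of length $N$ is a chain of frames $(V^n,u)$, for $0\leq n\leq N$, with the same coordinates and with $V^{n+1}\subset\Int V^n$.

A \emph{system} on a model $\fX$ is a finite family of charts $(V_j^\bullet,u_j)$ of length at least $2$, such that all $V_j^n$ are open in $\fX$, the model $\fX$ is adapted to all $(V_j^0,u_j)$, and the last members of the chains cover $X$.

To \emph{shrink} a system by $\sigma$ means to delete $V_j^0$ and $V_j^1$ from each chain, to renumber, and to replace $u_j$ by $u_j/\sigma$.
\end{defn}

Given a system and a point $y\in X$, we put
\[
J(y)=\{j:y\in V_j^1\}\neq\emptyset,\qquad V(y)=\bigcap_{j\in J(y)}V_j^0 .
\]
The affinoid $V(y)$ is open in $\fX$, so $(V(y),u_j)$ is a frame for every $j\in J(y)$. By Lemma \ref{separate} we can also choose a domain $Z(y)$, open in $\fX$, with
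\begin{equation}\label{Zy}
X\setminus\bigcup_{j\notin J(y)}V_j^1\ \subset\ Z(y)\ \subset\ X\setminus\bigcup_{j\notin J(y)}V_j^2 .
\end{equation}

\begin{lem}\label{dominate}
Let a system on $\fX$ be given. Fix $y\in X$, numbers $\theta$ and $\sigma$, an integer $N$, and finitely many pairs $P'\subset\Int P$ of domains open in $\fX$. Then there are a point $z\in X$ and a chart $(U^\bullet,w)$ of length $N$, with $y\in\Int U^N$, such that:
\begin{enumerate}
\item A domain open in $\fX$ contains $z$ if and only if it contains $y$. We have $\kappa(z)\geq\kappa(y)$, and $\kappa(z)\geq\sigma^d\vol_{u_j}(y)$ for $j\in J(y)$.
\item On $U^0$ we have $|w|<\theta^{-1}$ and $\theta\kappa(z)<\vol_w<\kappa(z)$.
\item The frame $(U^0,w)$ is standard and $\fX$ is adapted to it.
\item $U^0\subset V(y)\cap Z(y)$, and $U^0\cap V_j^1=\emptyset$ for $j\notin J(y)$. For each of the given pairs, $U^0\subset P$ if $y\in P'$, and $U^0\cap P'=\emptyset$ otherwise.
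\item $\sigma Q_{u_j}(x)\subset Q_w(x)$ for all $j\in J(y)$ and all geometric points $x$ of $U^0$.
\end{enumerate}
\end{lem}
\begin{proof}
Apply Lemma \ref{hull} to $V=V(y)$ and the $u_j$ with $j\in J(y)$, taking $s=\sigma^{1/2}$. Put $z=\xi(y)$. The group $\Gamma$ preserves the intersection of $V$ with every domain open in $\fX$. This gives the first claim of (1). In particular $z\in V_j^1$ exactly for $j\in J(y)$, and $z\in\Int V$.

The group $\Gamma$ also preserves $\Int V$, which is the complement of the boundary of the affinoid $V$. It preserves the metric and the functions $\vol_{u_j}$, and hence it preserves $\kappa$ on $\Int V$. As $z$ lies in the closure of $\Gamma y$, semicontinuity gives $\kappa(z)\geq\kappa(y)$. The derivative bound in Lemma \ref{hull}(1) gives
\[
\kappa(z)\geq s^d\vol_{u_j}(z)=s^d\vol_{u_j}(y)>0 .
\]
This proves (1).

Now apply Proposition \ref{local} to $z$ and $V$, with $\max(\theta,s)$ in place of $\theta$. We obtain $v\in\cO(V)^d$. Since $\xi$ is continuous and $\xi(z)=z$, the set
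\[
\Omega=\{x\in\Int V:|v(\xi(x))|<s^{-1}\}
\]
is a neighborhood of $z$. By Proposition \ref{local} and Lemma \ref{small}, there is a chart $(\tilde U^\bullet,v)$ of length $N$ inside $\Omega$, with $z\in\Int\tilde U^N$, which satisfies (2), (3) and (4).

Choose $\gamma\in\Gamma$ with $\gamma y\in\Int\tilde U^N$, and put $U^n=\gamma^{-1}\tilde U^n$ and $w=v\circ\gamma$. Properties (2), (3) and (4) are preserved by $\gamma$. For $x\in U^0$ we have
\[
|w(\xi(x))|=|v(\xi(\gamma x))|<s^{-1}.
\]
By Lemma \ref{hull}(1) and the Taylor formula, $|w|\leq s^{-1}$ on the cells $sQ_{u_j}$ through points of $U^0$. Lemma \ref{compare}(1) now gives (5).
\end{proof}

\subsection{Proof of Theorem \ref{geometric}}
Put $a=2d+4$ and choose $\theta$ with $\theta^{2a+2}\geq r$. In the construction the coordinates of a system will be divided finitely many times by numbers $\sigma$, each of which may be taken as close to $1$ as we like. We choose the $k$-th of them to be at least $\theta^{1/2^k}$, so that their product is at least $\theta$.

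\medskip
\noindent\emph{The initial system.}
Each point of $X$ has an affinoid neighborhood with \'etale coordinates $u$. Inside it we can find neighborhoods $V(t)=\{|f_1|\leq t,\dots,|f_k|\leq t\}$ of the point, for $t\in[1,t_0]\cap|C^\times|$ with $t_0>1$, such that $V(t)\subset\Int V(t')$ for $t<t'$. Choose finitely many such families $(V_j(t),u_j)$ for which the $V_j(1)$ cover $X$, and a model $\fX$ in which all $V_j(t_0)$ are open.

After dividing the $u_j$ by a small constant, all $(V_j(t),u_j)$ are frames and $\fX$ is adapted to them. By Lemma \ref{compare}(1) there is $\rho$ with $\rho Q_{u_i}(x)\subset Q_{u_j}(x)$ on all overlaps. Put
\[
\mu=\theta^d\min_j\min_{V_j(t_0)}\vol_{u_j/\rho}>0 .
\]
Choose $m_0>\max\kappa$ and an integer $n$ with $\theta^nm_0\leq\mu$. Put $N=4n+2$.

In each family $V_j(t)$ choose a chain of length $N$ which ends with $V_j(1)$. We make its members open by Proposition \ref{open}, taking for $\cF$ the frames $(V_i(t_0),u_i/\rho)$, and $V=W=V_j(t_0)$ with the single frame $u_j$. We obtain a system with coordinates $u_j/\rho$, up to the factors $\sigma$. We call its charts \emph{initial}.

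\medskip
\noindent\emph{The inductive step.}
Suppose that we have a system on a model $\fX$, a number $m>0$, and a domain $Z$, open in $\fX$, on which $\kappa<m$. At the start $Z=X$ and $m=m_0$. We will shrink the system twice, blow up $\fX$, and add new charts of length $N$ whose last members cover the compact set
\[
\Sigma=\{y\in Z:\kappa(y)\geq\theta m\}.
\]

\smallskip
\emph{Step 1: coordinates.}
Apply Lemma \ref{dominate} at the points of $\Sigma$, with a common $\sigma$. By compactness we get finitely many points $y_l\in\Sigma$ and charts $(P_l^0\supset P_l^1\supset P_l^2,\,v_l)$ such that the $P_l^2$ cover $\Sigma$. The points $z$ of the lemma lie in $Z$. Hence
\begin{equation}\label{upper}
|v_l|<\theta^{-1}\qquad\text{and}\qquad\vol_{v_l}<m\qquad\text{on }P_l^0 .
\end{equation}

Shrink the system by $\sigma$, and let $\cF$ be the family of its frames. We make each $P_l^i$ open by Proposition \ref{open}. We take $V=V(y_l)$ with the shrunken coordinates $u_j$ for $j\in J(y_l)$, and $W=V(y_l)\cap Z(y_l)$. Here $J(y_l)$, $V(y_l)$ and $Z(y_l)$ refer to the system before shrinking. Condition (2) of the proposition holds by \eqref{Zy}, and condition (3) by Lemma \ref{dominate}(5). These conditions persist when the cells of $\cF$ become smaller, so we can treat the $P_l^i$ one after the other. The charts $P_l^\bullet$ are not added to the system.

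\smallskip
\emph{Step 2: new charts.}
Apply Lemma \ref{dominate} at the points of $\Sigma$ once more. This time use the system and the model obtained in Step 1, and the pairs $P_l^2\subset\Int P_l^1$ and $P_l^1\subset\Int P_l^0$. We get finitely many points $y_k'\in\Sigma$ and charts $(U_k^\bullet,w_k)$ of length $N$ such that the $U_k^N$ cover $\Sigma$. By parts (1) and (2) of the lemma,
\begin{equation}\label{lower}
\vol_{w_k}>\theta\kappa(y_k')\geq\theta^2m .
\end{equation}

Suppose that $U_k^0$ meets $P_l^1$. Then $U_k^0\subset P_l^0$ by part (4). For a geometric point $x$ of $U_k^0$, Lemma \ref{compare}(1) gives $\theta Q_{w_k}(x)\subset Q_{v_l}(x)$. By \eqref{upper} and \eqref{lower}, the ratio of the volumes of these two cells is at least $\theta^{d+2}$. So Lemma \ref{compare}(2) yields
\begin{equation}\label{pinch}
\theta^aQ_{v_l}(x)\subset\theta Q_{w_k}(x)\subset Q_{v_l}(x).
\end{equation}

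For each $k$ choose $l(k)$ with $y_k'\in P_{l(k)}^2$. Then $U_k^0\subset P_{l(k)}^1$. The new charts are
\[
(U_k^\bullet,\ v_{l(k)}/\theta^{2a}).
\]
By \eqref{pinch} their cells lie in cells of $w_k$. So they are indeed charts, and the model is adapted to them. Shrink the old system a second time. Let $\cF$ now consist of its frames together with those of the new charts.

\smallskip
\emph{Step 3: making the new charts open.}
Fix $k$ and put $l=l(k)$. Below, $J(y_k')$ and $Z(y_k')$ refer to the system before the second shrinking. We have $J(y_k')\subset J(y_l)$, by Lemma \ref{dominate}(4) and because $y_k'\in P_l^0$. So for $j\in J(y_k')$ the current coordinates $u_j$ define a frame on $P_l^0$, by Lemma \ref{dominate}(5). We apply Proposition \ref{open} to
\[
U_k^i\ \subset\ W=P_l^1\cap Z(y_k')\ \subset\ V=P_l^0,
\]
using these frames and the frame $v_l/\theta^a$ on $V$.

Condition (1) holds by Step 1. Condition (3) holds for the $u_j$ by Lemma \ref{dominate}(5), and for $v_l/\theta^a$ by \eqref{pinch}.

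For condition (2), an old cell which meets $W$ belongs to some $j\in J(y_k')$, by \eqref{Zy}. Suppose that a cell of the new chart with index $k'$ meets $W$, and let $x$ be a geometric point of this cell. Then $U_{k'}^0$ meets both $P_l^1$ and $P_{l(k')}^1$. Applying \eqref{pinch} twice, we get
\[
\theta^aQ_{v_{l(k')}}(x)\subset\theta Q_{w_{k'}}(x)\subset Q_{v_l}(x).
\]
Hence $\theta^{2a}Q_{v_{l(k')}}(x)\subset\theta^aQ_{v_l}(x)$, which is condition (2).

After doing this for all $k$ and $i$, the old and the new charts together form a system on the resulting model. By Lemma \ref{separate} there is a domain $Z'\subset Z$, open in this model, which contains $Z\setminus\bigcup_kU_k^{N-1}$ and is disjoint from $\bigcup_kU_k^N$. It does not meet $\Sigma$, so $\kappa<\theta m$ on $Z'$. We replace $(Z,m)$ by $(Z',\theta m)$. This completes the inductive step.

\medskip
\noindent\emph{Conclusion.}
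Perform the step $n$ times. Each chain loses at most $4n$ members, so its last three members survive. We claim that the final $Z$ is empty. Otherwise apply Lemma \ref{dominate}(1) to a point $y\in Z$ and to an initial chart in $J(y)$. We obtain a point $z\in Z$ with $\kappa(z)\geq\mu\geq\theta^nm_0$, which is impossible.

Hence $X$ is covered by the domains $U_k^{N-1}$ created in the various steps. They are open in the final model $\fX$, and $\fX$ is adapted to their frames. The final coordinates $u$ on $U_k^{N-1}$ are a constant multiple of $v_{l(k)}$, and $|u|<\theta^{-2a-2}\leq r^{-1}$ on $P_{l(k)}^0$.

Cover $U_k^{N-1}$ by generic fibers $U$ of affine opens of $\fX$, each of which is rational in some $E_a$. Then $U$ is a union of cells, so $(U,u)$ is a frame. Since $(P_{l(k)}^0,v_{l(k)})$ is standard, $U$ is rational in $P_{l(k)}^0$, and $u$ has the required form.\qed

\section{Almost smooth models}
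It remains to show that the affine opens of Theorem \ref{geometric} are almost smooth. Let $\pi=p$ if $C$ has characteristic zero. Otherwise let $\pi$ be any element with $0<|\pi|<1$.

Let $(U,u)$ be as in the theorem, put $\rho=r^3$, and let $c\in\cO_C$ with $|c|=\rho^d$. We take $r$ so close to $1$ that
\begin{equation}\label{choice}
|c|^{4p}>\max(|\pi|,|\varpi|).
\end{equation}
Put $A=\cO^+(U)$ and $t_i=1+\lambda u_i$, where $|\lambda|=r^2$. Then $t$ maps $U$ to the torus $\{|t_i|=1\}$, and it is a composite of rational embeddings and a finite \'etale map. Through every $x\in U(C)$ there is a section of $t$ over the closed polydisc of radius $\rho$ around $t(x)$.

Let $U_n\to U$ be obtained by adjoining $p^n$-th roots of the $t_i$. Put
\[
A_\infty=\bigoplus_{e\in(\Z[1/p]\cap[0,1))^d}A\,t^e\ \subset\ A'=\varinjlim_n\cO^+(U_n).
\]
The Frobenius of $A'/\pi$ is surjective. In characteristic $p$ the ring $A'$ is perfect. In characteristic zero, the form of the map $t$ ensures that the tower $(U_n)$ is affinoid perfectoid \cite[Lem.~4.5]{Sch}, so the completion of $A'$ is a perfectoid ring \cite[Lem.~3.20]{BMS}.

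\begin{lem}\label{conductor}
We have $cA'\subset A_\infty$.
\end{lem}
\begin{proof}
Let $q=p^n$ and $f=\sum_ef_et^e\in\cO^+(U_n)$, with $f_e\in\cO(U)$. We must show that $|f_e(x)|\leq\rho^{-d}$ for every $x\in U(C)$.

Choose $b_i,b\in C$ with $b_i^q=t_i(x)$ and $|b|^q=\rho$. Substitute $t_i^{1/q}=b_i+bz_i$. Since $|p|\leq\rho$, the expression
\[
y_i=(t_i-t_i(x))/b^q
\]
becomes a monic polynomial of degree $q$ in $z_i$ with coefficients in $\cO_C$. The section of $t$ through $x$ therefore gives a map from the closed unit polydisc with coordinates $z$ to $U_n$. The pullback of $f$ lies in $\cO_C\langle z\rangle$.

The remainder of this pullback modulo $(y_1,\dots,y_d)$ is a polynomial with integral coefficients, of degree less than $q$ in each $z_i$. It is equal to $\sum_ef_e(x)t^e$. Substituting back $z_i=(t_i^{1/q}-b_i)/b$, we find $|f_e(x)|\leq|b|^{-d(q-1)}\leq\rho^{-d}$.
\end{proof}

The next proof is a quantitative form of the familiar argument that a perfect ring lifts along square-zero extensions.

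\begin{prop}\label{smooth}
The formal scheme $\Spf A$ is $c^{4p}$-smooth.
\end{prop}
\begin{proof}
Write $A=P/I$ with $P=\cO_C\langle x_1,\dots,x_n\rangle$. Put $M=I/I^2$ and $F=\bigoplus_iA\,dx_i$. We first construct a splitting modulo $\pi$.

Since $A$ is flat over $\cO_C$, the ring $S=P/(I^2,\pi)$ is a square-zero extension of $A/\pi$ by $M/\pi$. It has characteristic $p$. Lift the $t_i$ to $S$ and adjoin their $p$-power roots. We get a square-zero extension $S_\infty$ of $A_\infty/\pi$ by $M_\infty=\bigoplus_e(M/\pi)t^e$.

For $f\in A$ choose $g\in A'$ with $g^p\equiv f$ modulo $\pi A'$. By Lemma \ref{conductor} we have $cg\in A_\infty$. Let $\ell(f)\in S_\infty$ be the $p$-th power of a lift of $cg$. This does not depend on the lift. It does not depend on $g$ either: the element $g$ is unique modulo $\pi^{1/p}A'$, so $cg$ is unique modulo $\pi^{1/p}A_\infty$. It follows that $\ell$ is $\cO_C$-linear, that
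\[
\ell(f)\ell(f')=c^p\ell(ff'),
\]
and that $\ell(f)$ maps to $c^pf$ in $A_\infty/\pi$.

For $f\in P$, with image $\bar f\in A$, put $\delta(f)=c^pf-\ell(\bar f)\in M_\infty$. Expanding the relation $\delta(f)\delta(f')=0$ gives
\[
c^p\delta(ff')=f\cdot c^p\delta(f')+f'\cdot c^p\delta(f).
\]
So $c^p\delta$ is an $\cO_C$-linear derivation, and it equals $c^{2p}$ on $I$. Compose it with the projection $M_\infty\to M/\pi$, and lift the resulting linear map to $\psi_1:F\to M$. With $\epsilon=c^{2p}$ we obtain
\[
\psi_1\circ d=\epsilon+h,\qquad h(M)\subset\pi M .
\]

The module $M$ is finitely generated, hence $\pi$-adically complete and separated \cite{BL}. Its $\pi$-power torsion submodule $T$ is killed by $d$, since $F$ is torsion-free. So
\[
\epsilon T\subset\pi M\cap T=\pi T=(\pi/\epsilon)\,\epsilon T .
\]
As $|\pi/\epsilon|<1$, separatedness gives $\epsilon T=0$.

We can therefore define a linear map $h':M\to M$ by $h'(m)=\epsilon m'$, where $\pi m'=h(m)$. Then
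\[
\epsilon\psi_1\circ d=\epsilon^2\bigl(1+(\pi/\epsilon^2)h'\bigr).
\]
The last factor is invertible by \eqref{choice} and completeness. So $\psi=(1+(\pi/\epsilon^2)h')^{-1}\epsilon\psi_1$ satisfies $\psi\circ d=\epsilon^2=c^{4p}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $r$ as in \eqref{choice} and let $\fX$ be the model of Theorem \ref{geometric}. It is an admissible blow-up of $\fX_0$. It is normal, so its special fiber is reduced. It is $c^{4p}$-smooth by Proposition \ref{smooth}, and $c^{4p}$ divides $\varpi$.
\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Corollary \ref{arith}]
For (1), let $C$ be the completion of $\bar K$, and apply Theorem \ref{main} to the completion of $\mathcal X_0\otimes\cO_C$. The center of the blow-up is a finitely presented closed subscheme of $\mathcal X_0\otimes\cO_C/\varpi^k$ for some $k$. It is thus defined over $\cO_L$ for a finite extension $L/K(\varpi)$. Let $\mathcal X$ be its blow-up. The completed base change of $\mathcal X$ to $\cO_C$ is $\fX$, so the special fiber of $\mathcal X$ is geometrically reduced.

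On an affine open of $\mathcal X$, define $M$ and $F$ as above from a polynomial presentation. Then $\varpi$-smoothness means that the class of $\varpi$ vanishes in the cokernel of $\Hom(F,M)\to\Hom(M,M)$. This cokernel is finitely generated, and it is killed by a power of $\varpi$ because the generic fiber is smooth. So the vanishing can be checked after completion and base change to $\cO_C$.

For (2), choose a flat projective model over $\cO_F$ and an integer $N$ such that it is smooth over $\cO_F[1/N]$. Apply (1) with $\varpi=N^{1/n}$ at each place dividing $N$. Choose a finite extension of $F(N^{1/n})$ whose completions above these places contain the resulting local fields. Over its ring of integers blow up all the centers; they lie in distinct fibers.
\end{proof}

Finally, assume that $C$ has characteristic zero. For a model $\fX$, let $\nu$ be the projection from the pro-\'etale site of $X$ to the Zariski site of $\fX$. Following \cite[\S 8]{BMS}, put
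\[
\widetilde\Omega_\fX=L\eta_{\zeta_p-1}R\nu_*\widehat\cO_X^+ .
\]
For smooth $\fX$, the Hodge--Tate comparison of loc.\ cit.\ says that its cohomology sheaves are twists of the $\Omega^i_\fX$. In toric coordinates they are thus the exterior powers of $\cO_\fX^d$.

\begin{cor}\label{HT}
The model in Theorem \ref{main} can be chosen such that, locally on $\fX$ and for all $i\geq0$, there is a linear map $\bigwedge^i\cO_\fX^d\to\mathcal H^i(\widetilde\Omega_\fX)$ whose kernel and cokernel are killed by $\varpi$.
\end{cor}
\begin{proof}
Let $U$ be as above, and let $G=\Z_p^d$ be the Galois group of the tower $(U_n)$. Consider the maps
\[
H^i_{\mathrm{cont}}(G,\widehat{A_\infty})\to H^i_{\mathrm{cont}}(G,\widehat{A'})\to H^i(U_{\text{pro\'et}},\widehat\cO_X^+).
\]
The kernel and cokernel of the first are killed by $c$, by Lemma \ref{conductor}. The second is an almost isomorphism \cite[Lem.~4.10]{Sch}.

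The summand $A$ of $\widehat{A_\infty}$ contributes $\bigwedge^iA^d$ to the first group. On the Koszul complex of each summand $At^e$ with $e\neq0$, multiplication by $\zeta_p-1$ is homotopic to zero. After dividing out the $(\zeta_p-1)$-torsion we therefore get a map from $\bigwedge^iA^d$ whose kernel and cokernel are killed by $c^2$. The construction is compatible with passage to principal open subschemes of $\Spf A$. We conclude by sheafifying and using \cite[Lem.~6.4]{BMS}.
\end{proof}

\begin{rmk}
\begin{enumerate}
\item The Tate curve shows that $\varpi$ cannot be taken to be a unit in Theorem \ref{main}.
\item The model is in general not log smooth. The proof bounds the thickness of its singularities but not their type, and it gives no bound for the degree of $L/K$ in Corollary \ref{arith}.
\item The assumption on the residue characteristic is used only in this last section.
\end{enumerate}
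\end{rmk}

\end{document}
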